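# Shattering in spherical and Ising spin glasses begins exactly at the dynamical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** El Alaoui, Montanari and Sellke proved that the spherical pure $p$-spin Gibbs measure shatters when $p$ is large and $C<\beta<\beta_c$, for a large constant $C$. The conjectured range is $\beta_d<\beta<\beta_c$, for every $p\ge3$. We prove this conjecture, and its analogue for every finite mixture on the sphere and on the hypercube. We also prove the converse and find the optimal radius of the clusters. The same arguments identify the plateau of equilibrium Langevin and Glauber dynamics, and give transport disorder chaos throughout $(\beta_d,\beta_c)$.

## 1. Introduction

### 1.1 Setting

Let $\Omega_N$ be the sphere $\{x\in\mathbb R^N:\|x\|^2=N\}$ or the cube $\{\pm1\}^N$, with uniform probability measure $\mu_0$. Write $R(x,y)=\langle x,y\rangle/N$ and $|x|_N=\|x\|/\sqrt N$. Fix a nonzero polynomial $\xi_0(q)=\sum_{p\ge2}\gamma_p^2q^p$, with $\gamma_p\ge0$, and fix $\beta>0$. Put $\xi=\beta^2\xi_0$ and
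$$A(x)=\big(\beta\gamma_pN^{-(p-1)/2}x^{\otimes p}\big)_p,\qquad\text{so that}\qquad\langle A(x),A(y)\rangle=N\xi(R(x,y)).$$
For a standard Gaussian array $G$, the Hamiltonian is $H_G(x)=\langle G,A(x)\rangle$. The Gibbs measure is $\mu=\mu_G\propto e^{H_G}\mu_0$. The static threshold $\beta_c$ is defined by the property that $N^{-1}\mathbb E\log\int e^{H_G}d\mu_0\to\xi(1)/2$ exactly when $\beta\le\beta_c$.

Let $z$ be standard Gaussian, and set
$$\psi(s)=\frac s{1+s}\quad\text{(sphere)},\qquad\psi(s)=\mathbb E\tanh(s+\sqrt s\,z)\quad\text{(cube)}.$$
Thus $\psi(s)=\mathbb E\big(\mathbb E[a\mid\sqrt s\,a+z]\big)^2$, where $a$ is a standard Gaussian (sphere) or a uniform sign (cube). With $f(q)=\psi(\xi'(q))$ for $q\in[0,1]$, and $\sup\emptyset=0$, define
$$q_*(\beta)=\sup\{q:f(q)>q\},\qquad\bar q(\beta)=\max\{q:f(q)\ge q\},\qquad\beta_d=\inf\{\beta:q_*(\beta)>0\}.$$
This $\beta_d$ is the dynamical threshold predicted in [KT, CHS].

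We have $f(1)<1$. For $q>0$, the value $f(q)$ is continuous and strictly increasing in $\beta$. Hence $q_*>0$ if and only if $\beta>\beta_d$, and
$$\beta'<\beta\quad\Longrightarrow\quad\bar q(\beta')=0\ \text{ or }\ \bar q(\beta')<q_*(\beta).\tag{1.1}$$
In particular $\bar q=0$ for $\beta<\beta_d$, and $\bar q=q_*$ for all but countably many $\beta$.

For $q\in[0,1)$, writing $s=\xi'(q)$, define
$$\Phi(q)=\begin{cases}\frac12\big[\xi(q)+q+\log(1-q)\big]&\text{(sphere)},\\ \mathbb E\log\cosh(s+\sqrt s\,z)-\frac12(1+q)s+\frac12\xi(q)&\text{(cube)}.\end{cases}$$
Then $2\Phi'(q)$ equals $\xi'(q)-q/(1-q)$ on the sphere and $\xi''(q)(f(q)-q)$ on the cube. In both cases $\Phi'(q)$ has the sign of $f(q)-q$ on $(0,1)$. Put $\Sigma=-\Phi(q_*)$.

**Definition.** A *$(\rho,s,c)$-shattering decomposition* of $\mu$ is a finite family of Borel sets $\mathcal C_j\subseteq\Omega_N$ such that:

- **(S1)** $\mu(\mathcal C_j)\le e^{-cN}$;
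- **(S2)** each $\mathcal C_j$ lies in a ball of $\mathbb R^N$ of radius $\rho\sqrt N$;
- **(S3)** $\mu(\mathcal C_j)\ge(1-e^{-cN})\mu(\mathcal C_j^+)$, where $\mathcal C_j^+$ is the $s\sqrt N$-neighbourhood of $\mathcal C_j$;
- **(S4)** distinct clusters are at distance at least $s\sqrt N$;
- **(S5)** $\mu(\bigcup_j\mathcal C_j)\ge1-e^{-cN}$.

This is Definition 1 of [AMS], with radius in place of diameter. Such a family is a shattering decomposition in their sense, with parameters $(c,2\rho,s,s)$. Condition (S2) is vacuous for $\rho\ge1$, so we take $\rho<1$.

An event has *overwhelming* probability if its probability is at least $1-e^{-cN}$ for some $c>0$ and all large $N$.

### 1.2 Previous results

*Sphere.* Ben Arous and Jagannath [BJ] treated pure models with $p\ge4$ and $\beta$ near $\beta_c$. Their clusters are shown to carry mass $e^{-o(N)}$. El Alaoui, Montanari and Sellke [AMS] obtained (S1)–(S5) for large $p$ and $C<\beta<\beta_c$. They also obtained it under the hypothesis that the Franz–Parisi potential increases on a subinterval of $[0.9999,1]$. Kim [K] excluded shattering in the sense of [BJ], which uses bands around critical points, for $\beta\le\beta_d$ and $p=3$, with partial results for $p\ge4$.

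*Cube.* Gamarnik, Jagannath and Kızıldağ [GJK] proved shattering for $\sqrt{\log2}<\beta<\sqrt{2\log2}$ and large $p$. El Alaoui [E] used a soft overlap gap property to lower the left endpoint to $(1+o_p(1))\sqrt{2\log p/p}$. This matches $\beta_d$ to leading order as $p\to\infty$. A diluted analogue appears in [ZSSJ].

*Mixtures.* Auffinger, El Alaoui and Sellke [AES] showed that the Franz–Parisi potential is non-monotone just below $\beta_c$ when the static transition is discontinuous and a genericity condition holds. They record the sharp criterion as open.

*Dynamics.* Dembo and Subag [DS] derived the limiting equations for spherical Langevin dynamics started from the Gibbs measure. These describe the dynamical transition when $N\to\infty$ is taken before $t\to\infty$.

To my knowledge, shattering on all of $(\beta_d,\beta_c)$ was not known for any fixed $p\ge3$, on either state space.

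### 1.3 New results

**Theorem 1 (sharp shattering).** Consider any mixture $\xi_0$ as above, on the sphere or the cube. Let $0<\beta<\beta_c$ and $0<\rho<1$.

**(a)** If $\rho^2>1-q_*(\beta)$, there are $s,c>0$ such that $\mu$ has a $(\rho,s,c)$-shattering decomposition with overwhelming probability. Moreover $\Sigma>0$, and for any given $\delta>0$ one can arrange that every cluster has mass at most $e^{-N(\Sigma-\delta)}$.

**(b)** If $\rho^2\le1-q_*(\beta)$, then for all $s,c>0$ the probability that some family satisfies (S2), (S4) and (S5) tends to $0$.

So, for $\beta<\beta_c$, shattering occurs if and only if $\beta>\beta_d$. The infimum of the possible cluster radii is $\sqrt{1-q_*}$.

**Corollary 2.** Consider the spherical pure $p$-spin model with any $p\ge3$ and $\beta<\beta_c$. Shattering in the sense of [AMS], with some diameter parameter $r<\sqrt2$, holds if and only if
$$\beta>\beta_d(p)=\sqrt{\frac{(p-1)^{p-1}}{p(p-2)^{p-2}}}.$$

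*Proof.* Here $f(q)>q$ means $\beta^2pq^{p-2}(1-q)>1$. The left side is largest at $q=\frac{p-2}{p-1}\ge\frac12$. This gives the formula for $\beta_d$, and shows that $2\sqrt{1-q_*}<\sqrt2$ when $\beta>\beta_d$. Now apply Theorem 1(a). Conversely, by Jung's theorem, a set of diameter $r\sqrt N$ lies in a ball of radius $r\sqrt{N/2}$, so Theorem 1(b) applies. ∎

Let $P_t$ be the semigroup of Langevin dynamics (sphere) or Glauber dynamics (cube). The respective Dirichlet forms, for vector-valued $\varphi$, are
$$\mathcal E(\varphi)=\int\|\nabla\varphi\|^2d\mu,\qquad\mathcal E(\varphi)=\frac12\sum_i\int c_i(x)\,\|\varphi(x^{\oplus i})-\varphi(x)\|^2d\mu.$$
Here $\nabla$ is the spherical gradient, $x^{\oplus i}$ is $x$ with spin $i$ flipped, and $1/c_i(x)=1+e^{H_G(x)-H_G(x^{\oplus i})}$. Given $G$, the autocorrelation of the stationary process is
$$C_N(t)=\mathbb E[R(\sigma_0,\sigma_t)\mid G]=\int|P_{t/2}\,\mathrm{id}|_N^2\,d\mu.$$
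It is nonnegative and nonincreasing in $t$.

**Theorem 3 (the plateau).** Let $0<\beta<\beta_c$ and $\varepsilon>0$.

**(a)** For some $c>0$, with overwhelming probability, $C_N(t)\ge q_*-\varepsilon$ for all $t\le e^{cN}$.

**(b)** If $\log t_N/\log N\to\infty$, then $C_N(t_N)\le\bar q+\varepsilon$ with probability tending to $1$.

Thus $C_N(t_N)\to q_*$ on every superpolynomial, subexponential time scale whenever $\bar q=q_*$. On the sphere, (b) is close to what [DS] and monotonicity in $t$ already give. Its main new content is for Glauber dynamics.

The last result was conjectured in [AMS] for pure spherical models. Let $W_{2,N}$ be the quadratic Wasserstein distance for the norm $|\cdot|_N$.

**Theorem 4 (transport disorder chaos).** Let $\beta_d<\beta<\beta_c$, and let $\theta/N\le\varepsilon_N\le1$ for a fixed $\theta>0$. Put $G'=(1-\varepsilon_N)G+\sqrt{2\varepsilon_N-\varepsilon_N^2}\,W$, where $W$ is an independent copy of $G$. Then $\liminf_N\mathbb E\,W_{2,N}(\mu_G,\mu_{G'})>0$.

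**Scope.** In their large-$p$, large-$\beta$ regime, [AMS] obtain spherical caps whose separation exceeds their diameter. Our clusters are general Borel sets, and $s$ may be small. Theorem 1(a) gives at least $e^{N(\Sigma-\delta)}/2$ clusters, in agreement with the predicted complexity $\Sigma$. We do not prove a matching upper bound on their number.

**Method.** There are three main steps.

1. The replica-symmetric upper bound on the Franz–Parisi potential is attained at $q_*$. This gives a barrier around a typical sample (§§2–3).
2. Random ball carving, an idea from [CKR], turns the barrier into clusters (§4). The centres are averages of replicas, as in Subag's work [S].
3. Suppose a function of the sample is insensitive to single coordinates. We show it can be recovered from similar functions that ignore the couplings of one coordinate. A cavity computation then bounds how much it reveals about the sample (§§5–6).

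We use two standard facts freely. Free energies restricted to deterministic sets are within any fixed $\eta>0$ of their means with overwhelming probability. Also, each pure component of $H_G$ has supremum norm $O(N)$, in mean and with overwhelming probability.

## 2. The model in an external field

We use the following published results. For $h\ge0$,
$$F(h):=\lim_N\frac1N\mathbb E\log\int e^{H_G(x)+h\langle x,\mathbf1\rangle}d\mu_0=\inf_\alpha\mathcal P_h(\alpha).$$
Here $\alpha$ ranges over distribution functions of probability measures on $[0,1]$, with support bounded away from $1$ in the spherical case. On the cube, $\mathcal P_h$ is the Parisi functional [T1, P]. On the sphere [T2, C1],
$$\mathcal P_h(\alpha)=\frac12\int_0^1\Big[(\xi'(t)+h^2)\alpha(t)+\frac1{\int_t^1\alpha}-\frac1{1-t}\Big]dt.$$
The functional is convex in $\alpha$; for the cube this is [AC]. Its value at $\alpha_q=1_{[q,1]}$ is
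$$\mathcal P_h(\alpha_q)=\begin{cases}\frac12\big[\xi(1)-\xi(q)+h^2(1-q)+\frac q{1-q}+\log(1-q)\big]&\text{(sphere)},\\ \mathbb E\log\cosh(h+\sqrt{\xi'(q)}\,z)+\frac12\big[\xi(1)-\xi(q)-(1-q)\xi'(q)\big]&\text{(cube)}.\end{cases}\tag{2.1}$$

Its derivative at $\alpha_q$ in the direction $\alpha-\alpha_q$ is $\frac12\int_0^1(\alpha-\alpha_q)D\,dt$. On the sphere, direct differentiation gives
$$D(t)=\xi'(t)+h^2-\int_0^t\frac{du}{(1-\max(u,q))^2}.$$
On the cube [C2, JT], $D(t)=\xi''(t)(\mathbb Eu_t^2-t)$. Here $u_t=\mathbb E[\tanh X_{\max(t,q)}\mid X_t]$ and, for a Brownian motion $B$,
$$X_0=h,\qquad dX_t=1_{t\ge q}\,\xi''(t)\tanh X_t\,dt+\sqrt{\xi''(t)}\,dB_t.$$
On the cube we also use the standard identities $\psi(s)=\mathbb E\tanh^2(s+\sqrt s\,z)$ and $\psi'(s)=\mathbb E\cosh^{-4}(s+\sqrt s\,z)$.

Set $h_q=q/(1-q)$ on the sphere and $h_q=\xi'(q)$ on the cube. Substituting in (2.1) gives
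$$F(h_q)\le\mathcal P_{h_q}(\alpha_q)=\tfrac12\xi(1)+\Phi(q)+qh_q-\xi(q),\qquad0\le q<1.\tag{2.2}$$

**Lemma 5.** If $f(q)=q$ and $h=h_q$, then $D=2\Phi'$ on $[q,1)$. If $q_*>0$, then equality holds in (2.2) at $q=q_*$.

*Proof.* On the sphere, for $t\ge q$,
$$D(t)=\xi'(t)+\frac{q^2-q}{(1-q)^2}-\frac1{1-t}+\frac1{1-q}=\xi'(t)-\frac t{1-t}.$$
On the cube, let $\phi_s$ be the $N(0,s)$ density. The symmetrization of $N(s,s)$ has density $e^{-s/2}\cosh(x)\phi_s(x)$. After time $q$, the transition density of $X$ is $e^{-v/2}\frac{\cosh y}{\cosh x}\phi_v(y-x)$, where $v$ is the increment of $\xi'$. Since $X_q\sim N(\xi'(q),\xi'(q))$, the symmetrized law of $X_t$ is the symmetrization of $N(\xi'(t),\xi'(t))$. So $\mathbb Eu_t^2=f(t)$, which proves the first claim.

Now take $q=q_*>0$. Then $f(q)=q$, and $f(t)\le t$ for $t\ge q$. Hence $D\le0$ on $[q,1)$, $f'(q)\le1$, and $\Phi''(q)\le0$. We claim that $D\ge0$ on $[0,q]$.

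On the sphere, $D$ is convex on $[0,q]$, vanishes at $q$, and has left derivative $2\Phi''(q)\le0$ there. The claim follows.

On the cube, let $a_k$ be the orthonormal Hermite coefficients of $z\mapsto\tanh(h+\sqrt{\xi'(q)}\,z)$. For $t\le q$,
$$\mathbb Eu_t^2=\sum_{k\ge0}a_k^2\big(\xi'(t)/\xi'(q)\big)^k,$$
which is convex in $t$. At $t=q$ it has value $q$ and left derivative $\xi''(q)\,\mathbb E\cosh^{-4}X_q=f'(q)\le1$. Therefore $\mathbb Eu_t^2\ge t$ on $[0,q]$, as claimed.

For every $\alpha$, the difference $\alpha-\alpha_q$ is nonnegative on $[0,q)$ and nonpositive on $[q,1]$. So all directional derivatives at $\alpha_q$ are nonnegative. By convexity, $\alpha_q$ is a minimizer. ∎

**Lemma 6.** If $\beta<\beta_c$, then $\xi''(0)<1$, and $\sup_{[\delta,1)}\Phi<0$ for every $\delta\in(0,1)$. In particular $\Sigma>0$ for $\beta_d<\beta<\beta_c$.

*Proof.* We have $\mathcal P_0(\alpha_0)=\xi(1)/2$. By Lemma 5 with $q=0$, the derivative at $\alpha_0$ towards $\alpha$ is $-\int\Phi\,d\alpha$. Hence $\beta\le\beta_c$ if and only if $\Phi\le0$.

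The condition $\Phi\le0$ forces $\xi''(0)=f'(0)\le1$. Applying this at a slightly larger $\beta$ gives $\xi''(0)<1$.

Suppose $\Phi(q)=0$ for some $q\in(0,1)$. Then $\Phi'(q)=0$, so $f(q)=q$, and therefore $\partial\Phi(q)/\partial(\beta^2)=\xi_0(q)/2>0$. This contradicts $\Phi\le0$ at slightly larger $\beta$. Finally, $\Phi$ is decreasing near $1$. ∎

The criterion $\Phi\le0$ also shows that $\beta_d<\beta_c$ whenever $\gamma_2=0$. Indeed, $\Phi'$ is then negative near $0$ and near $1$, locally uniformly in $\beta$. At $\beta_d$ we have $\Phi'\le0$, hence $\Phi<0$ on $(0,1)$. By continuity this persists slightly above $\beta_d$.

For $\sigma\in\Omega_N$, let $K_{k,\varepsilon}(\sigma)$ be the set of $(x^1,\dots,x^k)\in\Omega_N^k$ such that all overlaps $R(x^j,\sigma)$ and $R(x^j,x^l)$, $j\ne l$, lie within $\varepsilon$ of $q_*$.

**Lemma 7.** If $q_*>0$, then for all $k\ge1$ and $\varepsilon>0$,
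$$\liminf_N\frac1{Nk}\mathbb E\log\int_{K_{k,\varepsilon}(\mathbf1)}e^{\sum_jH_G(x^j)}d\mu_0^{\otimes k}\ \ge\ \tfrac12\xi(1)+\Phi(q_*)-\xi(q_*).$$

*Proof.* First suppose $\gamma_2,\gamma_3,\gamma_4>0$. Write $q=q_*$, $h=h_q$ and $b_p=\beta\gamma_p$. Let $\nu$ be the Gibbs measure in the field $h\mathbf1$.

The limit $F$ is convex in the field and in each $b_p$. With $q$ held fixed, (2.1) is a smooth upper bound for $F$. By Lemma 5 it touches $F$ at the given parameters. So $F$ is differentiable there in each variable, with the same derivatives as (2.1):
$$\partial_hF=q,\qquad\partial_{b_p}F=b_p(1-q^p).$$

For $\varepsilon'>0$ and small $u>0$, Markov's inequality gives
$$\tfrac1N\log\nu\big(\pm(R(x,\mathbf1)-q)\ge\varepsilon'\big)\le F(h\pm u)-F(h)\mp uq-u\varepsilon'+o_{\mathbb P}(1).$$
The deterministic part is negative for small $u$. Hence $R(x,\mathbf1)\to q$ in probability under $\mathbb E\nu$.

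By Gaussian integration by parts, the $b_p$-derivative at finite $N$ is $b_p(1-\mathbb E\iint R^p\,d\nu\,d\nu)$. Derivatives of convex functions converge wherever the limit is differentiable. So $\mathbb E\iint R^p\,d\nu\,d\nu\to q^p$ for $p=2,3,4$. The polynomial $(r^2-q^2)^2+r^2(r-q)^2$ has no linear term, is nonnegative, and vanishes only at $r=q$. Therefore $R(x^1,x^2)\to q$ in probability.

It follows that $\nu^{\otimes k}(K_{k,\varepsilon'}(\mathbf1))\to1$ in probability for each $\varepsilon'\in(0,\varepsilon]$. By concentration, the liminf in the lemma is at least $F(h)-h(q+\varepsilon')$. Let $\varepsilon'\to0$ and use equality in (2.2).

For a general mixture, apply this case to $\xi_\delta(r)=(1-\delta)\xi(r)+\delta^2(r^2+r^3+r^4)$. For small $\delta$ we have $\xi_\delta'\le\xi'$ on $[q_*,1]$, so $q_*(\xi_\delta)\le q_*$. Pointwise convergence gives $\liminf_{\delta\to0}q_*(\xi_\delta)\ge q_*$. Thus $q_*(\xi_\delta)\to q_*$, and for small $\delta$ the set $K_{k,\varepsilon/2}$ for $\xi_\delta$ lies inside the set $K_{k,\varepsilon}$ for $\xi$. On a fixed set, the expected free energy is Lipschitz in $(b_p)$, uniformly in $N$. Let $\delta\to0$. ∎

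## 3. The Gibbs measure around a typical sample

We use planting, as in [ACO, AMS]. Under $\mathbb P$, the array $G$ is standard Gaussian and $\sigma\sim\mu_G$. Under $\mathbb Q$, we draw $\sigma\sim\mu_0$ and set $G=A(\sigma)+W$, with $W$ an independent standard Gaussian array. Under both laws, the conditional law of $\sigma$ given $G$ is $\mu_G$, and
$$\frac{d\mathbb Q}{d\mathbb P}=\Lambda:=e^{-N\xi(1)/2}\int e^{H_G}d\mu_0.$$
Consequently, for every event $E$ and every $a>0$,
$$\mathbb P(E)\le\mathbb Q(E)/a+\mathbb P(\Lambda<a).\tag{3.1}$$

The upper bound in the next proposition is the replica-symmetric bound used in [AMS, AES]. The matching lower bound at $q_*$ is what produces the barrier.

**Proposition 8.** Fix $\eta,\varepsilon>0$, $k\ge1$ and $0\le a<b\le1$. With overwhelming $\mathbb Q$-probability,
$$\Lambda\,\mu\{x:a\le|R(x,\sigma)|\le b\}\le\exp\Big(N\big(\sup_{[a,b)}\Phi+\eta\big)\Big),\tag{3.2}$$
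$$\Lambda^k\,\mu^{\otimes k}(K_{k,\varepsilon}(\sigma))\ge e^{-Nk(\Sigma+\eta)}\qquad\text{if }q_*>0.\tag{3.3}$$
If $\beta<\beta_c$, both bounds hold with overwhelming $\mathbb P$-probability, with the factors of $\Lambda$ deleted.

*Proof.* Under $\mathbb Q$ we have $H_G(x)=H_W(x)+N\xi(R(x,\sigma))$. By symmetry we may take $\sigma=\mathbf1$. Write $R=R(x,\sigma)$. If $q\le|R|\le q+\delta$, then $\xi(R)\le\xi(q)+\xi'(1)\delta+h_q(|R|-q)$. So
$$\Lambda\,\mu\{q\le|R|\le q+\delta\}\le e^{N(\xi(q)-qh_q-\xi(1)/2+\xi'(1)\delta)}\sum_\pm\int e^{H_W(x)\pm h_q\langle x,\mathbf1\rangle}d\mu_0.$$
The two integrals have the same law. Use (2.2) and concentration, and cover $[a,b]$ by finitely many such intervals with $q\in[a,b)$ and $\delta$ small. This proves (3.2).

For (3.3), restrict the integral to $K_{k,\varepsilon'}(\sigma)$ with $\varepsilon'$ small. On this set $\xi(R(x^j,\sigma))\ge\xi(q_*-\varepsilon')$. Apply Lemma 7 and concentration.

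If $\beta<\beta_c$, then for every $\eta'>0$ we have $|\log\Lambda|\le\eta'N$ with overwhelming $\mathbb P$-probability. The last assertion now follows from (3.1), since $\eta$ is arbitrary. ∎

The converse will require ordinary contiguity. The last step of the next proof is Talagrand's convexity argument [T3].

**Lemma 9.** If $\beta<\beta_c$ and $\mathbb Q(E_N)\to0$, then $\mathbb P(E_N)\to0$.

*Proof.* By Lemma 6, choose $\delta>0$ and $\lambda<1$ with $\xi(r)\le\lambda r^2/2$ for $|r|\le\delta$. Work under $\mathbb Q$ and write
$$\Lambda\int\big(1+NR(x,\sigma)^2\big)d\mu(x)=Z_1+Z_2,$$
where $Z_1$ is the contribution of $|R|\le\delta$. The even moments of $\sqrt NR$ under $\mu_0$ are at most the Gaussian ones. Hence
$$\mathbb E_{\mathbb Q}Z_1\le\int(1+NR^2)e^{\lambda NR^2/2}d\mu_0\le C.$$
By (3.2) and Lemma 6, $Z_2$ is exponentially small with overwhelming probability. So is $Z_2/\Lambda$, since $\mathbb E_{\mathbb Q}\Lambda^{-1}=1$. As $Z_2/\Lambda\le1+N$, we get $\mathbb E_{\mathbb Q}[Z_2/\Lambda]\to0$.

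It follows that $\Lambda\le Z_1+Z_2$ and $\Lambda^{-1}$ are tight under $\mathbb Q$. So is
$$1+N\iint R^2\,d\mu\,d\mu=\Lambda^{-1}\mathbb E_{\mathbb Q}[Z_1\mid G]+\mathbb E_{\mathbb Q}[Z_2/\Lambda\mid G].$$
Moreover $\|\nabla_G\log\Lambda\|^2=N\iint\xi(R)\,d\mu\,d\mu\le\xi(1)N\iint R^2\,d\mu\,d\mu$. Thus for some constant $M$ the set
$$\mathcal A=\{G:|\log\Lambda|\le M,\ \|\nabla_G\log\Lambda\|\le M\}$$
has $\mathbb Q(\mathcal A)\ge1/2$, and hence $\mathbb P(\mathcal A)\ge e^{-M}/2$.

Since $\log\Lambda$ is convex in $G$, we have $\log\Lambda(G)\ge-M-M\operatorname{dist}(G,\mathcal A)$. By Gaussian concentration, this distance is tight under $\mathbb P$. So $\Lambda^{-1}$ is tight under $\mathbb P$, and (3.1) finishes the proof. ∎

## 4. Construction of the clusters: proof of Theorem 1(a)

The hypothesis gives $q_*>0$, and Lemma 6 gives $\Sigma>0$. The function $f(q)-q$ is real-analytic on $(0,1)$ and not identically zero. It is therefore positive on a left neighbourhood of $q_*$. Choose $\varepsilon>0$ so small that
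$$5\varepsilon<q_*,\qquad2\varepsilon<\min(\Sigma,\delta),\qquad1-q_*+4\varepsilon\le\rho^2,$$
and $\Phi$ is strictly increasing on $[q_*-5\varepsilon,q_*]$. Recall that $\Phi$ is nonincreasing on $[q_*,1)$. Put
$$\Delta=\Phi(q_*)-\Phi(q_*-\varepsilon)>0,\qquad k=\lceil1/\varepsilon\rceil,\qquad\eta=\min\{\varepsilon,\Delta/(4k)\}.$$

Call $\sigma$ *good* if
$$\mu\{x:R(x,\sigma)\ge q_*-5\varepsilon\}\le e^{-N(\Sigma-\eta)},\tag{4.1}$$
$$\mu\{x:q_*-2\varepsilon\le R(x,\sigma)\le q_*-\varepsilon\}\le e^{-N(\Sigma+\Delta-\eta)},\tag{4.2}$$
$$\mu^{\otimes k}(K_{k,\varepsilon}(\sigma))\ge e^{-Nk(\Sigma+\eta)}.\tag{4.3}$$
By Proposition 8 and Markov's inequality, with overwhelming probability the points that are not good have exponentially small mass. Fix such a $G$.

Consider a tuple $\mathbf x=(x^1,\dots,x^k)$. Say that it *touches* $\sigma$ if $R(x^j,x^l)\le q_*+\varepsilon$ for all $j\ne l$, and $\min_jR(x^j,\sigma)\ge q_*-2\varepsilon$. Say that it *captures* $\sigma$ if, in addition, $\min_jR(x^j,\sigma)\ge q_*-\varepsilon$.

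Draw independent tuples $\mathbf x_1,\mathbf x_2,\dots$ from $\mu^{\otimes k}$, and set
$$\mathcal C_n=\{\sigma\text{ good}:\ \mathbf x_n\text{ captures }\sigma\text{, and no earlier tuple touches }\sigma\}.$$

**Covering.** Fix a good $\sigma$. Every tuple in $K_{k,\varepsilon}(\sigma)$ touches $\sigma$, so almost surely some $\mathbf x_n$ does. A tuple that touches $\sigma$ without capturing it has one entry in the set in (4.2), and all entries in the set in (4.1). So the first touching tuple fails to capture $\sigma$ with probability at most
$$\frac{k\,e^{-N(\Sigma+\Delta-\eta)}\,e^{-N(k-1)(\Sigma-\eta)}}{e^{-Nk(\Sigma+\eta)}}=k\,e^{-N(\Delta-2k\eta)}\le k\,e^{-N\Delta/2}.$$
By Fubini's theorem, some realization of the tuples leaves at most this much good mass uncovered. Fix such a realization. For a small constant $c>0$, finitely many of the $\mathcal C_n$, each of positive mass, have total mass at least $1-e^{-3cN}$. Keep only these.

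**Separation.** Let $\sigma\in\mathcal C_n$ and $\sigma'\in\mathcal C_{n'}$ with $n<n'$. The tuple $\mathbf x_n$ captures $\sigma$ and does not touch $\sigma'$. So $R(x_n^j,\sigma-\sigma')>\varepsilon$ for some $j$, and therefore $|\sigma-\sigma'|_N>\varepsilon$.

**Radius.** Let $z_n=k^{-1}\sum_jx_n^j$. Then $|z_n|_N^2\le1/k+q_*+\varepsilon\le q_*+2\varepsilon$. For $\sigma\in\mathcal C_n$,
$$|\sigma-z_n|_N^2\le1-2(q_*-\varepsilon)+q_*+2\varepsilon=1-q_*+4\varepsilon\le\rho^2.$$

**Mass.** The barycentre of a measure minimizes the mean squared distance. So the barycentre of $\mu(\cdot\mid\mathcal C_n)$ has squared $|\cdot|_N$-norm at least $q_*-4\varepsilon$. This quantity is the mean overlap of two independent samples from $\mu(\cdot\mid\mathcal C_n)$. Their overlap is therefore at least $q_*-5\varepsilon$ with probability at least $\varepsilon$. Every point of $\mathcal C_n$ satisfies (4.1), so for large $N$,
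$$\mu(\mathcal C_n)\le\varepsilon^{-1}e^{-N(\Sigma-\eta)}\le e^{-N(\Sigma-2\varepsilon)}.$$

**Bottlenecks.** Take $s=\varepsilon/3$. The neighbourhoods $\mathcal C_n^+$ are disjoint, so $\sum_n\mu(\mathcal C_n^+\setminus\mathcal C_n)\le e^{-3cN}$. Delete every cluster with $\mu(\mathcal C_n^+\setminus\mathcal C_n)>e^{-cN}\mu(\mathcal C_n^+)$. The deleted clusters have total mass at most $e^{-2cN}$.

The remaining family satisfies (S1)–(S5), provided $c$ was chosen with $c\le\Sigma-2\varepsilon$. ∎

## 5. A cavity bound for stable labels

In this section we work under $\mathbb Q$. A sequence is *negligible* if it is $O(N^{-a})$ for every $a$.

Let $\sigma^{(i)}$ be $\sigma$ with its $i$th coordinate replaced by $0$. On the sphere, rescale it to have norm $\sqrt N$. Then $\sigma_i$ and $\sigma^{(i)}$ are independent, and
$$\|\sigma-\sigma^{(i)}-\sigma_ie_i\|\le\frac{\sigma_i^2}{\sqrt N},\qquad\|\sigma-\sigma^{(i)}\|\le\sqrt2\,|\sigma_i|,\qquad\mathbb E\sigma_i^4\le3,\qquad\mathbb Q(\sigma_i^2>u)\le2e^{-u/2}.\tag{5.1}$$

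**Lemma 10.** Suppose that under each of two laws $\mathbb Q_1,\mathbb Q_2$ we have $\sigma\sim\mu_0$, and that given $\sigma$ a vector $Z$ is Gaussian with identity covariance. Suppose the two conditional means are at squared distance at most $C\sigma_i^2$, for a fixed $i$. Then every event $E$ determined by $\sigma$, $Z$ and independent randomness satisfies
$$\mathbb Q_2(E)\le3\,\mathbb Q_1(E)^\kappa,\qquad\kappa=\frac1{2(C+1)}.$$

*Proof.* Given $\sigma$, the likelihood ratio has second moment at most $e^{C\sigma_i^2}$. By Cauchy–Schwarz, $\mathbb Q_2(E)\le2e^{-u/2}+e^{Cu/2}\mathbb Q_1(E)^{1/2}$ for every $u\ge0$. Choose $u$ so that $e^{-u/2}=\mathbb Q_1(E)^\kappa$. ∎

Let $\mathcal N=\Omega_N$ on the cube. On the sphere, let $\mathcal N\subset\Omega_N$ be a Euclidean $1$-net with at most $(3\sqrt N)^N$ points. In both cases $\log|\mathcal N|\le N^2$ for large $N$. For $x\in\mathbb R^N$, let $\pi(x)$ be a nearest point of $\mathcal N$, with ties broken by a fixed order.

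A *labelling* is a sequence, indexed by $N$, of measurable, countably valued functions $L(G,\omega,x)$ that depend on $x$ only through $\pi(x)$. Here $\omega$ is auxiliary randomness, independent of $(\sigma,G)$. The labelling is *stable* if
$$\max_i\mathbb Q\big(L(G,\omega,\sigma)\ne L(G,\omega,\sigma^{(i)})\big)\quad\text{is negligible.}$$

For $t\ge0$ let $y_t=\sqrt t\,\sigma+g$, with $g$ an independent standard Gaussian vector. Define
$$m(L,t)=\mathbb E[\sigma\mid G,\omega,L(G,\omega,\sigma),y_t],\qquad Q(L,t)=|m(L,t)|_N^2.$$
Finally, let $w(q)=\max(q-\bar q,0)$.

**Proposition 11.** Every stable labelling satisfies $\mathbb E\,w(Q(L,0))\to0$.

The proof rests on the next lemma. It says that if $Q$ violates the fixed-point equation above $\bar q$, then another stable labelling reveals more about $\sigma$.

**Lemma 12.** Let $L$ be stable, let $t=t_N\to0$, and put $Q=Q(L,t)$. There are a stable labelling $L'$ and a sequence $t'\to0$ with the following property. Put $\delta_N=\max\{\mathbb EQ(L',t')-\mathbb EQ,0\}$. Then for each fixed $M\ge1$,
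$$\mathbb E\big[w(Q)(Q-f(Q))\big]\le3M^{-2}+C_M\sqrt{\delta_N}+o(1),$$
where $C_M$ depends only on $M$ and $\xi$.

*Proof.* Write $m=m(L,t)$. Since $Q=N^{-1}\sum_im_i^2$, we can choose a deterministic $i=i_N$ with
$$\mathbb E[w(Q)m_i^2]\ge\mathbb E[w(Q)Q].\tag{5.2}$$
Put $\tau=\sigma^{(i)}$. Split $G=(G^-,Y)$, where $Y$ consists of the entries with at least one index equal to $i$.

*Step 1: labels that do not use $Y$.* Let $U_1,\dots,U_{N^3}$ be independent standard Gaussian arrays of the same shape as $Y$. Put $\ell_j=L((G^-,U_j),\omega,\tau)$. Given $G^-$, $\omega$ and all the $U_j$, these labels are functions of $\pi(\tau)$. Their joint conditional entropy is therefore at most $N^2$. By the chain rule, some $0\le n<N^3$ satisfies
$$\operatorname{Ent}(\ell_{n+1}\mid G^-,\omega,U_1,\dots,U_{n+1},\ell_1,\dots,\ell_n)\le1/N.$$
We dropped the later $U_j$ from the conditioning because they are independent of everything displayed.

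Put $\omega'=(\omega,U_1,\dots,U_n)$ and $\ell'=(\ell_1,\dots,\ell_n)$. Guessing the most likely value fails with probability at most the entropy. So there is a function $\Gamma$ with
$$\mathbb Q\big(\ell_{n+1}\ne\Gamma(G^-,U_{n+1},\omega',\ell')\big)\le1/N.\tag{5.3}$$
Define
$$L'(G,\omega',x)=\big(L((G^-,U_j),\omega,x)\big)_{j\le n},$$
so that $\ell'=L'(G,\omega',\tau)$.

The conditional mean of $Y$ given $\sigma$ has squared norm $N[\xi(1)-\xi(1-\sigma_i^2/N)]\le\xi'(1)\sigma_i^2$. Lemma 10 thus applies when $Y$ is exchanged with a $U_j$, in either direction. This has two consequences. First, $L'$ is stable, by a union bound over $j\le N^3$. Second, by (5.3) and the stability of $L$,
$$L(G,\omega,\sigma)=\Gamma(G^-,Y,\omega',\ell')\quad\text{with probability }1-o(1).\tag{5.4}$$

*Step 2: decoupling coordinate $i$.* Let $V(\tau)=\partial_iA(\tau)$. Since $\tau_i=0$, the array $A(\tau)$ is supported on the entries of $G^-$, and $V(\tau)$ on those of $Y$. Also $\langle V(\tau),V(\tau')\rangle=\xi'(R(\tau,\tau'))$ when $\tau_i=\tau'_i=0$.

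On the ball of radius $\sqrt N$, the first and second derivatives of $A$ have operator norms $O(1)$ and $O(N^{-1/2})$. So by (5.1),
$$\|A(\sigma)-A(\tau)-\sigma_iV(\tau)\|\le C\sigma_i^2/\sqrt N.$$

We will choose $t'\in[t,t+N^{-1/2}]$. Under $\mathbb Q$, write $y=y_{t'}$. Let $\widehat{\mathbb Q}$ be the law under which instead
$$G=A(\tau)+\sigma_iV(\tau)+W,\qquad y=\sqrt{t'}\,\tau+g.$$
Given $\sigma$, the two means of $(G,y)$ are at a distance that tends to $0$ in probability. Hence the two laws of $(\sigma,G,\omega',y)$ are at total variation distance $o(1)$.

Let $\mathcal F$ be generated by $(G^-,\omega',\ell',y)$. Under $\widehat{\mathbb Q}$, the spin $\sigma_i$, the noise in $Y$, and the pair $(\tau,\mathcal F)$ are mutually independent. Let $\nu$ be the $\widehat{\mathbb Q}$-conditional law of $\tau$ given $\mathcal F$. Write $m'$ for its mean and $S$ for its covariance, and put $Q'=|m'|_N^2$.

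We use the standard Gaussian channel identity $\frac d{dt'}\widehat{\mathbb E}\operatorname{tr}S=-\widehat{\mathbb E}\operatorname{tr}S^2$; see [EM] for this method of concentrating overlaps. Since $0\le\operatorname{tr}S\le N$, we can choose $t'\in[t,t+N^{-1/2}]$ with $\widehat{\mathbb E}\operatorname{tr}S^2\le N^{3/2}$.

Consequently, suppose $v$ is conditionally independent of $\tau$ given $\mathcal F$, and $|v|_N\le1$. Then
$$\widehat{\mathbb E}\,R(\tau-m',v)^2\le\widehat{\mathbb E}\|S\|_{\rm op}/N\le N^{-1/4}.\tag{5.5}$$
Applying this twice shows that $R(\tau^1,\tau^2)-Q'\to0$ in $L^2$, for independent samples $\tau^1,\tau^2$ from $\nu$.

*Step 3: the cavity computation* (compare [LM]). Let $\bar V=\int V\,d\nu$. Then $\|\bar V\|^2=\iint\xi'(R)\,d\nu\,d\nu$, so $\|\bar V\|^2-\xi'(Q')\to0$ in probability.

Given $\mathcal F$ and $\sigma_i=a$, the law of $Y$ is $\int N(aV(\tau),I)\,d\nu(\tau)$. Compare its density with that of $N(a\bar V,I)$, both taken relative to $N(0,I)$. Their squared $L^2$ distance is
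$$\iint e^{a^2\xi'(R)}d\nu\,d\nu-2\int e^{a^2\langle V,\bar V\rangle}d\nu+e^{a^2\|\bar V\|^2}\ \le\ \iint e^{a^2\xi'(R)}d\nu\,d\nu-e^{a^2\|\bar V\|^2},$$
by Jensen's inequality. The right side tends to $0$ in probability, uniformly for bounded $a$.

The law of $\sigma_i$ is that of a uniform sign on the cube. On the sphere it converges in total variation to $N(0,1)$. So, up to $o(1)$ in total variation, $Y$ is a scalar Gaussian observation of $\sigma_i$ with signal-to-noise ratio $\|\bar V\|^2$, as in the definition of $\psi$.

Let $\phi$ be any function of $\mathcal F$, $Y$ and independent randomness, with $|\phi|\le M$. The posterior mean maximizes $\mathbb E[2a\phi-\phi^2]$, so
$$\widehat{\mathbb E}\big[w(Q')(2\sigma_i\phi-\phi^2)\big]\le\widehat{\mathbb E}\big[w(Q')f(Q')\big]+o(1).\tag{5.6}$$
Total variation bounds suffice here and below, because the integrands are bounded in $L^2$.

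*Step 4: comparing $Q'$ with $Q$.* The observation $y_t$ can be simulated from $y_{t'}$ and independent noise. So by (5.4) there is a function $\hat m$ of $(G,\omega',\ell',y)$ and independent noise, with $|\hat m|_N\le1$, that equals $m$ with $\mathbb Q$-probability $1-o(1)$. Hence
$$\text{the }\widehat{\mathbb Q}\text{-law of }(\sigma,\hat m)\text{ and the }\mathbb Q\text{-law of }(\sigma,m)\text{ are at total variation distance }o(1).\tag{5.7}$$

If $Y$ were replaced by pure noise, $\hat m$ would be conditionally independent of $\tau$ given $\mathcal F$, and (5.5) would apply. By Lemma 10, it follows that $R(\tau-m',\hat m)\to0$ in $\widehat{\mathbb Q}$-probability with the actual $Y$. Using (5.1) and (5.7),
$$\widehat{\mathbb E}|\hat m-m'|_N^2=\widehat{\mathbb E}Q'+\widehat{\mathbb E}\big[|\hat m|_N^2-2R(\tau,\hat m)\big]+o(1)=\widehat{\mathbb E}Q'-\mathbb EQ+o(1).$$

Next, $m'$ is a function of $(G,\omega',\ell',y)$, and $\ell'=L'(G,\omega',\sigma)$ with probability $1-o(1)$. So the same function can serve under $\mathbb Q$ as an estimator of $\sigma$, based on the data that define $m(L',t')$. It cannot do better than the posterior mean. Therefore
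$$\widehat{\mathbb E}Q'=\widehat{\mathbb E}\big[2R(\tau,m')-|m'|_N^2\big]\le\mathbb EQ(L',t')+o(1).$$
The last two displays give $\widehat{\mathbb E}(|\hat m|_N^2-Q')^2\le4\delta_N+o(1)$.

Let $[u]$ denote $u$ truncated to $[-M,M]$, and take $\phi=[\hat m_i]$ in (5.6). The functions $w$ and $wf$ are Lipschitz. So we may replace $Q'$ by $|\hat m|_N^2$ on both sides, at a cost of $C_M\sqrt{\delta_N}+o(1)$. Then (5.7) yields
$$\mathbb E\big[w(Q)(2\sigma_i[m_i]-[m_i]^2)\big]\le\mathbb E[w(Q)f(Q)]+C_M\sqrt{\delta_N}+o(1).$$
The left side equals $\mathbb E\big[w(Q)\big(m_i^2-(m_i-[m_i])^2\big)\big]$. By (5.2) and $\mathbb Em_i^4\le3$, this is at least $\mathbb E[w(Q)Q]-3M^{-2}$. ∎

*Proof of Proposition 11.* Suppose a stable labelling $L_0$ has $\mathbb E\,w(Q(L_0,0))\ge\varepsilon>0$ along a subsequence. Restrict to that subsequence.

Consider the pairs $(L,t)$ such that $t\to0$, $L$ is stable, and $L$ and its auxiliary randomness include those of $L_0$ as components. The map $m\mapsto w(|m|_N^2)$ is convex. By conditional Jensen, each such pair has $\mathbb E\,w(Q)\ge\varepsilon$, where $Q=Q(L,t)$. So $Q\ge\bar q+\varepsilon/2$ with probability at least $\varepsilon/2$. Since $f(q)<q$ for $q>\bar q$,
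$$\mathbb E[w(Q)(Q-f(Q))]\ge\frac{\varepsilon^2}4\min_{\bar q+\varepsilon/2\le q\le1}(q-f(q))=:c_0>0.$$

Let $\mathsf v\le1$ be the supremum of $\limsup_N\mathbb EQ(L,t)$ over these pairs. Given $\delta>0$, choose a pair whose value exceeds $\mathsf v-\delta$, and apply Lemma 12. Adjoining $L_0$ to $L'$ preserves stability and cannot decrease $\mathbb EQ(L',t')$. Hence $\limsup_N\mathbb EQ(L',t')\le\mathsf v$, and so $\liminf_N\delta_N\le\delta$.

Lemma 12 now gives $c_0\le3M^{-2}+C_M\sqrt\delta$. This is false if we choose $M$ large and then $\delta$ small. ∎

## 6. Dynamics and the converse

### Proof of Theorem 3(b)

By Lemma 9 it suffices to work under $\mathbb Q$. Write $T=t_N$ and $\varphi(x)=\varphi(G,x)=(P_{T/2}\,\mathrm{id})(x)$, so that $|\varphi|_N\le1$. The spectral theorem gives
$$\mathcal E(\varphi)\le N/T,\qquad\int\big[2R(x,\varphi(x))-|\varphi(x)|_N^2\big]d\mu=2C_N(T/2)-C_N(T)\ge C_N(T).\tag{6.1}$$

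We claim that, for $x=\pi(\sigma)$ and for $x=\pi(\sigma^{(i)})$,
$$\mathbb E\|\varphi(\sigma)-\varphi(x)\|\text{ is negligible, uniformly in }i.\tag{6.2}$$

*Cube.* Here $x\in\{\sigma,\sigma^{\oplus i}\}$. Given $\sigma$, the variable $H_G(\sigma)-H_G(\sigma^{\oplus i})$ is Gaussian with bounded mean and variance. So $\mathbb E[1/c_i(\sigma)]\le C$. By Cauchy–Schwarz and (6.1), $\mathbb E\|\varphi(\sigma)-\varphi(\sigma^{\oplus i})\|\le\sqrt{2CN/T}$.

*Sphere.* By rotation invariance, $\mathbb E[\|\nabla\varphi(G,v)\|^2\mid\sigma=v]$ does not depend on $v\in\Omega_N$. By (6.1) it is at most $N/T$. Let $d=\|\sigma-x\|\le1+\sqrt2|\sigma_i|$. For $v$ on a shortest geodesic from $\sigma$ to $x$, we have $\|A(v)-A(\sigma)\|\le Cd$. Changing the mean of $G$ from $A(\sigma)$ to $A(v)$, and using Cauchy–Schwarz, gives $\mathbb E[\|\nabla\varphi(G,v)\|\mid\sigma]\le e^{C'd^2}\sqrt{N/T}$. Integrating along the geodesic,
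$$\mathbb E\big[\|\varphi(\sigma)-\varphi(x)\|\mid\sigma\big]\le\min\Big\{2\sqrt N,\ 2d\,e^{C'd^2}\sqrt{N/T}\Big\}.$$
Use the second bound when $\sigma_i^2\le a\log T$, for a small constant $a$, and the first bound otherwise. By (5.1) the expectation is $O(\sqrt N\,T^{-a'})$ for some $a'>0$. This proves (6.2).

Now let $\omega$ be uniform on $[0,1]^N$, and round coordinatewise:
$$L(G,\omega,x)=\lfloor N\varphi(G,\pi(x))+\omega\rfloor\in\mathbb Z^N.$$
Two values of $\varphi$ at Euclidean distance $r$ receive different labels with probability at most $N^{3/2}r$. So $L$ is stable, by (6.2). Also, $\tilde\varphi=L(G,\omega,\sigma)/N$ satisfies $\mathbb E\|\tilde\varphi-\varphi(\sigma)\|\to0$.

With $m=m(L,0)$, we have $Q(L,0)\ge2R(m,\tilde\varphi)-|\tilde\varphi|_N^2$. Take the conditional expectation given $G$. Since $\tilde\varphi$ is a function of the label, $m$ may then be replaced by $\sigma$. By (6.1), $\mathbb E[Q(L,0)\mid G]$ is at least $C_N(T)$, up to an error that tends to $0$ in $L^1$. Jensen's inequality and Proposition 11 now give $\mathbb E\,w(C_N(T))\to0$. ∎

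### Clusters force a plateau

**Lemma 13.** Suppose $\mu$ has a family satisfying (S2), (S4) and (S5), with $\rho<1$. Then $C_N(t)\ge1-\rho^2-o(1)$ for all $t\le e^{cN/2}$. The error depends only on $N,s,c$.

*Proof.* Discard empty clusters. Let $z_j$ be the centres of the balls in (S2), so that $|z_j|_N\le2$. Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Set
$$\zeta(x)=\sum_jz_j\,\chi\Big(\frac{\operatorname{dist}(x,\mathcal C_j)}{s\sqrt N}\Big).$$
At most one term is nonzero at any point. For large $N$, the integrand of $\mathcal E(\zeta)$ vanishes on the clusters. So $\mathcal E(\zeta)\le C_sN^2e^{-cN}$.

In the rest of the proof, norms and inner products are those of $L^2(\mu;\mathbb R^N)$. The spectral theorem gives $\|P_{t/2}\zeta-\zeta\|^2\le t\,\mathcal E(\zeta)\to0$. By self-adjointness,
$$NC_N(t)=\|P_{t/2}\,\mathrm{id}\|^2\ge2\langle\mathrm{id},P_{t/2}\zeta\rangle-\|\zeta\|^2=N-\|\mathrm{id}-\zeta\|^2-o(N)\ge N(1-\rho^2-o(1)).\qquad∎$$

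**Proof of Theorem 3(a).** If $q_*=0$, use $C_N\ge0$. Otherwise apply Theorem 1(a) with $\rho^2$ slightly above $1-q_*$, and then Lemma 13. ∎

**Proof of Theorem 1(b).** Fix $s,c>0$. With overwhelming probability, $\sup|H_G|\le CN$. Choose $\beta'<\beta$ so close to $\beta$ that, on this event, the Gibbs measure at $\beta'$ has density at most $e^{cN/2}$ with respect to $\mu$.

Any family satisfying (S2), (S4) and (S5) at $\beta$ then satisfies them at $\beta'$, with $c/2$ in place of $c$. By Lemma 13, the autocorrelation at $\beta'$ and time $e^{\sqrt N}$ is then at least $1-\rho^2-o(1)$.

But $1-\rho^2$ is positive and at least $q_*(\beta)$. So (1.1) gives $\bar q(\beta')<1-\rho^2$. By Theorem 3(b) at $\beta'$, the probability of such a large autocorrelation tends to $0$. ∎

## 7. Proof of Theorem 4

As in [AMS], the idea is that fresh disorder randomizes the cluster weights.

Since $2\varepsilon_N-\varepsilon_N^2\ge\theta/N$, we can write $G'=G''+\sqrt{\theta/N}\,U$, where $U$ is standard Gaussian and independent of $(G,G'')$. Let $G^\pm=G''\pm\sqrt{\theta/N}\,U$. Both pairs $(G,G^\pm)$ have the law of $(G,G')$. By the triangle inequality, it suffices to bound $\mathbb E\,W_{2,N}(\mu_{G^+},\mu_{G^-})$ from below.

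The array $G''$ is $\sqrt{1-\theta/N}$ times a standard Gaussian array $\tilde G$. So with high probability $\mu''=\mu_{G''}$ has bounded density with respect to $\mu_{\tilde G}$. Two facts therefore hold with high probability:

- by Theorem 1(a), there are clusters $\mathcal C_j$ satisfying (S2) and (S4), with fixed $\rho<1$ and $s>0$, of total $\mu''$-mass $1-o(1)$;
- by Proposition 8 and Lemma 6, $\iint|R|\,d\mu''d\mu''=o(1)$.

Condition on such a $G''$. Put $\mu_j=\mu''(\cdot\mid\mathcal C_j)$ and
$$X_j^\pm=\int e^{\pm\sqrt{\theta/N}\,H_U-\theta\xi(1)/2}\,d\mu_j.$$
Define $X^\pm$ in the same way, with $\mu''$ in place of $\mu_j$. Then $\mu_{G^\pm}(\mathcal C_j)=\mu''(\mathcal C_j)X_j^\pm/X^\pm$.

The variables $X^\pm$ have mean $1$ and variance $\iint e^{\theta\xi(R)}d\mu''d\mu''-1=o(1)$. Hence
$$\mathbb E\sum_j\big|\mu_{G^\pm}(\mathcal C_j)-\mu''(\mathcal C_j)X_j^\pm\big|\le\mathbb E|X^\pm-1|=o(1).\tag{7.1}$$
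In particular, the clusters carry expected mass $1-o(1)$ under $\mu_{G^\pm}$.

Let $z_j$ be the centre in (S2), and put $v_j=z_j/|z_j|_N$. For $x\in\mathcal C_j$ we have $2R(x,z_j)\ge|z_j|_N^2+1-\rho^2$, so $R(x,v_j)\ge\sqrt{1-\rho^2}$. Thus for every $p\ge1$,
$$\iint R^p\,d\mu_j\,d\mu_j=N^{-p}\Big\|\int x^{\otimes p}d\mu_j\Big\|^2\ge\Big(\int R(x,v_j)^p\,d\mu_j\Big)^2\ge(1-\rho^2)^p.$$
The power series of $r\mapsto\sinh(\theta\xi(r))$ has nonnegative coefficients. Therefore
$$\mathbb E(X_j^+-X_j^-)^2=4\iint\sinh(\theta\xi(R))\,d\mu_j\,d\mu_j\ge4\sinh\big(\theta\xi(1-\rho^2)\big)>0.$$
By Jensen's inequality, the fourth moments of $X_j^\pm$ are uniformly bounded. Hölder's inequality then gives $\mathbb E|X_j^+-X_j^-|\ge c_1$, for a constant $c_1>0$. With (7.1),
$$\mathbb E\sum_j\big|\mu_{G^+}(\mathcal C_j)-\mu_{G^-}(\mathcal C_j)\big|\ge c_1-o(1).$$

Any coupling of $\mu_{G^+}$ and $\mu_{G^-}$ must move at least half of this sum between distinct clusters, up to the mass that lies outside all clusters. By (S4),
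$$\mathbb E\,W_{2,N}(\mu_{G^+},\mu_{G^-})\ge sc_1/2-o(1).\qquad∎$$

## References

- [ACO] D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.
- [AMS] A. El Alaoui, A. Montanari, M. Sellke. Shattering in pure spherical spin glasses. arXiv:2307.04659.
- [AC] A. Auffinger, W.-K. Chen. The Parisi formula has a unique minimizer. *Comm. Math. Phys.* 335 (2015).
- [AES] A. Auffinger, A. El Alaoui, M. Sellke. On the discontinuous breaking of replica symmetry and shattering in mean-field spin glasses. arXiv:2506.02238.
- [BJ] G. Ben Arous, A. Jagannath. Shattering versus metastability in spin glasses. *Comm. Pure Appl. Math.* 77 (2024).
- [CKR] G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. *SIAM J. Comput.* 34 (2005).
- [C1] W.-K. Chen. The Aizenman–Sims–Starr scheme and Parisi formula for mixed $p$-spin spherical models. *Electron. J. Probab.* 18 (2013).
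- [C2] W.-K. Chen. Variational representations for the Parisi functional and the two-dimensional Guerra–Talagrand bound. *Ann. Probab.* 45 (2017).
- [CHS] A. Crisanti, H. Horner, H.-J. Sommers. The spherical $p$-spin interaction spin-glass model: the dynamics. *Z. Phys. B* 92 (1993).
- [DS] A. Dembo, E. Subag. Dynamics for spherical spin glasses: Gibbs distributed initial conditions. arXiv:2503.23342.
- [E] A. El Alaoui. Near-optimal shattering in the Ising pure $p$-spin and rarity of solutions returned by stable algorithms. arXiv:2412.03511.
- [EM] A. El Alaoui, A. Montanari. An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory* 68 (2022).
- [GJK] D. Gamarnik, A. Jagannath, E. C. Kızıldağ. Shattering in the Ising $p$-spin glass model. *Probab. Theory Related Fields* (2025).
- [JT] A. Jagannath, I. Tobasco. Some properties of the phase diagram for mixed $p$-spin glasses. *Probab. Theory Related Fields* 167 (2017).
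- [K] T. Kim. Non-shattering at and above the dynamical temperature in the spherical pure $p$-spin model. arXiv:2608.14369.
- [KT] T. R. Kirkpatrick, D. Thirumalai. $p$-spin-interaction spin-glass models: connections with the structural glass problem. *Phys. Rev. B* 36 (1987).
- [LM] M. Lelarge, L. Miolane. Fundamental limits of symmetric low-rank matrix estimation. *Probab. Theory Related Fields* 173 (2019).
- [P] D. Panchenko. The Parisi formula for mixed $p$-spin models. *Ann. Probab.* 42 (2014).
- [S] E. Subag. Free energy landscapes in spherical spin glasses. *Duke Math. J.* 173 (2024).
- [T1] M. Talagrand. The Parisi formula. *Ann. of Math.* 163 (2006).
- [T2] M. Talagrand. Free energy of the spherical mean field model. *Probab. Theory Related Fields* 134 (2006).
- [T3] M. Talagrand. *Mean Field Models for Spin Glasses*, Vols. I–II. Springer, 2011.
- [ZSSJ] L. Zhou, N. Shutty, M. Sellke, S. P. Jordan. Gibbs sampling in the shattered phase by decoded quantum interferometry. arXiv:2609.40345.
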